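\documentclass[10pt, a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[UKenglish]{babel}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\oo}{^{\circ}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\pSL}{(P)SL}

\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\factname}{}
\newtheorem*{namedfact}{\factname}
\newenvironment{fact}[2]{\renewcommand{\factname}{#1}\begin{namedfact}[{#2}]}{\end{namedfact}}
\theoremstyle{remark}
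\newtheorem*{notation*}{Notation}
\newtheorem{step}{Step}[proposition]
\renewcommand{\thestep}{\arabic{step}}
\newenvironment{proofstep}{\begin{proof}[Proof of Step \thestep]}{\end{proof}}

\title{One Involution Is Enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We linearise all faithful, irreducible modules of connected groups of finite Morley rank with involutions. It follows that a simple group with an involution and a faithful module is algebraic, as Borovik and Deloro conjectured.
\end{abstract}

\section{The Theorem and its Background}

\subsection{The background}

This article is about groups of finite Morley rank acting on abelian groups; the general theory is in \cite{BN,ABC}. According to the Cherlin-Zilber Conjecture, an infinite simple group of finite Morley rank should be algebraic. In the same spirit, an irreducible module $V$ for a connected group $G$ should be a vector space on which $G$ acts linearly.

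For torsion-free $V$ this is a theorem of Loveys and Wagner \cite{LW}. In exponent $p$, where definable additive maps need not be linear, it is known under additional hypotheses. Zilber's Field Theorem covers groups with an infinite abelian normal subgroup. Deloro \cite{DActions} treated modules of rank $2$, and Borovik and Deloro \cite{Bingo} those of rank $3$, up to a configuration later removed by Fr\'econ \cite{Frecon}. Berkman and Borovik treated groups whose Pr\"ufer $2$-rank, or degree of generic transitivity, is as large as $\rk V$ \cite{BBPseudo,BBAffine}. Borovik \cite{Borovik} proved linearity when $G$ is already known to be algebraic.

For an abstract simple group with involutions, Borovik and Deloro conjectured that the mere existence of a faithful module of odd prime exponent forces algebraicity \cite[Conjecture 8]{Survey}. The classification programme does not give this. Its identification theorems \cite{BBKebap} need Pr\"ufer rank at least $3$, small groups leave open configurations \cite{DJ}, and its inductive arguments assume that the simple sections they meet are algebraic. The last obstacle is serious: in the absence of a Feit-Thompson theorem, $G$ may involve unknown simple groups without involutions.

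\subsection{The theorem}

We call an action on $V$ \emph{linear} if $V$ is definably a finite-dimensional vector space over a definable, algebraically closed field, and the group acts by linear maps.

\begin{theorem*}
Let $G$ be a connected group of finite Morley rank acting definably, faithfully and irreducibly on an abelian group $V$. If $G$ contains an involution, then the action is linear.

If moreover $V$ has exponent $p$, then $G$ is a central product of a good torus and of quasi-simple algebraic groups in characteristic $p$.
\end{theorem*}

Nothing is assumed about the rank of $V$, the Pr\"ufer rank of $G$, or the sections of $G$. We obtain Conjectures 8 and 5 of \cite{Survey}.

\begin{corollary}\label{c:CZ}
An infinite simple group of finite Morley rank which contains an involution and acts definably and faithfully on an abelian group $V$ is an algebraic group over an algebraically closed field. If $V$ has exponent $p$, the field has characteristic $p$.
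\end{corollary}

\begin{corollary}\label{c:transitive}
Let $G$ be a connected group of finite Morley rank, simple modulo a finite centre, acting definably and faithfully on an abelian group $V$. If $G$ is transitive on $V\setminus\{0\}$ and has a generic orbit on $V^2$, then $G=\SL_n(\K)$ in its natural action on $V\simeq\K^n$.
\end{corollary}

We also answer the pseudoreflection problem of Borovik and Cherlin \cite[Conjecture 7]{Survey} outside exponent $2$. For exponent $2$ see \cite[Theorem III.1.5 and Proposition IV.5.2]{ABC}.

\begin{corollary}\label{c:pseudo}
Let $G$ be a connected group of finite Morley rank acting definably, faithfully and irreducibly on an abelian group $V$ not of exponent $2$. Suppose that $G$ has a definable, connected, abelian subgroup $R\neq1$ which is transitive on $[V,R]\setminus\{0\}$, with $V=[V,R]\oplus C_V(R)$. Then $G=\GL_n(\K)$ in its natural action on $V\simeq\K^n$, and $[V,R]$ is a line.
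\end{corollary}

The strategy is that of \cite{Bingo}. A module of exponent $p$ forces connected soluble subgroups to be unipotent-by-toral. One then tries to glue together the partial vector space structures which proper subgroups put on eigenspaces, and turns to strongly embedded subgroups when this fails. To glue in arbitrary rank we follow Borovik \cite{Borovik} in decomposing $V$ under finite subgroups. The new ingredient is that the weights of a torus can be \emph{ordered}, compatibly with all Galois twists. This provides positive and negative root groups in a group about which nothing is known. The arguments on maximal intersections and on involutions in cosets go back to Bender and Brauer, by way of \cite{CJ,DJ}.

\subsection{What remains}

We do not linearise groups without involutions, and in particular we do not exclude that a simple bad group has a module. By the Theorem, groups without involutions are now the only obstacle to the linearity of all irreducible modules of connected groups.

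\subsection{Prerequisites}

We work in a saturated structure of finite Morley rank. Groups and actions are definable, with obvious exceptions such as $2$-tori. An element is \emph{generic} if it is so over a model containing all parameters fixed so far, and $d(x)$ is the definable hull of $x$. From \cite{BN} we freely use Zilber's Indecomposability and Field Theorems, torsion lifting, conjugacy of Sylow $2$-subgroups, and the normaliser condition in nilpotent groups.

Modules are connected. An $X$-module is \emph{irreducible} if $X\oo$ acts non-trivially and there is no proper, non-zero, invariant subgroup; it suffices to test definable subgroups. If $A$ is a composition factor of a module and $X\oo$ acts non-trivially on $A$, then $A/C_A(X\oo)$ is irreducible. We call these the \emph{irreducible factors} of the module.

A group has \emph{characteristic $p$} if it is a section of a group acting faithfully on a module of exponent $p$. In such a group, \emph{unipotent} means connected, nilpotent and of exponent a power of $p$, and \emph{torus} means good torus. The largest normal unipotent subgroup of $X$ is $O_p(X)$. Unipotent-by-finite $p$-groups are nilpotent. A subtorus of a torus $\tau$ is the hull of its torsion, so it is defined over any model over which $\tau$ is.

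\begin{fact}{Soluble Groups}{\cite[Lemma 2]{Bingo}}
A connected soluble group $X$ of characteristic $p$ has the form $O_p(X)\rtimes\tau$, where $\tau$ is a torus without elements of order $p$. A connected group acting faithfully on a module of exponent $p$ is unipotent if and only if it centralises all composition factors.
\end{fact}

\begin{fact}{Torality Principles}{\cite{Cherlin,AB,BC}}
Let $X$ be connected of characteristic $p$. Its maximal tori are conjugate. For any torus $\tau\leq X$ one has $N_X\oo(\tau)=C_X(\tau)$. For primes $q\neq p$, every $q$-element lies in a $q$-torus. If $X$ has a non-trivial torus, its generic element has infinite order.
\end{fact}

A \emph{$K$-group} is a group whose infinite simple sections are algebraic.

\begin{fact}{Linear Groups}{\cite{Poizat}, \cite[Theorem 2.6]{Mustafin}}
If $\K$ is a field of finite Morley rank and positive characteristic, then definable subgroups of $\GL_n(\K)$ are $K$-groups.
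\end{fact}

If $X$ is a connected $K$-group of characteristic $p$, then $X/O_p(X)$ is a central product of a torus and of quasi-simple algebraic groups in characteristic $p$ \cite{AC}. A definable group acts on such a component by algebraic automorphisms, and by inner ones if it is connected \cite[Theorem 8.4]{BN}. Every unipotent subgroup of $X$ lies in a connected soluble subgroup containing a maximal torus, so the normaliser condition gives:
\begin{equation}\label{e:K}
\text{if $U\leq X$ is unipotent and $N_X\oo(U)=U$, then $U=X$.}
\end{equation}

\begin{fact}{Centralisers and Involutions}{\cite{BBC}}
Let $X\neq 1$ be connected. Every element of $X$ has an infinite centraliser. If $X$ has an involution, its Sylow $2$-subgroups are infinite.
\end{fact}

We recall some elementary facts. If $i,j$ are involutions and $d(ij)$ contains none, then $ij$ has a unique square root $y\in d(ij)$; one has $i^y=j$, and the involution $iy$ swaps $i$ and $j$. Now let $i$ be an involutive automorphism of a connected group $X$. If $C_X(i)$ is finite, then $i$ inverts $X$. If $N\trianglelefteq X$ is $i$-invariant and has no involutions, then $C_X(i)$ covers $C_{X/N}(i)$. Finally:
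\begin{equation}\label{e:polar}
\text{if $d(i\,i^x)$ has no involution for generic $x\in X$, then $C_X(i)$ is connected.}
\end{equation}
Indeed, as in \cite{BBC}, the generically defined map $x\mapsto x(i\,i^x)^{-1/2}\in C_X(i)$ commutes with left translation by $C_X(i)$, so all cosets of $C_X\oo(i)$ have generic preimages.

A subgroup is \emph{TI} if it meets its other conjugates trivially. A connected subgroup $Y$ of a connected group $X$ is \emph{generous} if its conjugates cover a generic subset of $X$. This holds if $N_X\oo(Y)=Y$ and all but finitely many elements of $Y$ lie in no other conjugate. Also, a subgroup which contains a generic subset of an $X$-conjugacy class contains the whole class, as one sees by intersecting its conjugates.

\subsection{Three Generalities}

The first lemma is folklore.

\begin{lemma}\label{l:Schur}
Let $V$ be an irreducible $X$-module of exponent $p$. The action is linear if $\End_X(V)$ is infinite. It is also linear if $X$ is connected and has a connected normal subgroup $N$ which acts non-trivially on $V$, and linearly on each irreducible $N$-submodule.
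\end{lemma}
\begin{proof}
Fix $v\neq0$. By indecomposability there is $m$ such that every vector is a sum of at most $m$ elements of $Xv$. So homomorphisms between irreducible modules are definable, and are determined by the image $v'$ of $v$. A given $v'$ occurs if and only if every relation $\sum x_sv=0$ of length at most $3pm$ also holds of $v'$. Hence $\End_X(V)$ is a definable division ring. If it is infinite, it is an algebraically closed field, over which $V$ has finite dimension.

In the second case $C_V(N)=0$, and $V$ is a finite direct sum of irreducible $N$-modules. These are isomorphic, as $X$ is connected. The ring generated by $N$ is therefore a matrix ring over an infinite field, and its centre acts definably on $V$. The connected group $X$ normalises this field, hence centralises it.
\end{proof}

The next two lemmas give all the control we need over sections without involutions. In both, $p$ is odd and $X$ is connected of characteristic $p$.

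\begin{lemma}\label{l:line}
Let $M=N_X\oo(M)$ be a TI subgroup of $X$, and $i$ an involutive automorphism of $X$ with $C_X\oo(i)\leq M$. Let $Y\neq1$ be a connected subgroup inverted by $i$. Then $Y$ lies in a conjugate of $M$, or in a connected soluble subgroup containing a non-trivial torus.
\end{lemma}
\begin{proof}
Suppose not, and take $Y$ maximal. It is abelian, and no non-trivial torus normalises it; in particular it is unipotent. It meets each $M^x$ trivially, as otherwise $Y\leq N_X\oo(M^x)=M^x$. So $Y\cap N_X(M)$ is finite.

Let $z\in Y\setminus N_X(M)$ and $y=z^2$. Then $iy=i^z$, so $C_X(i)\cap C_X(y)\leq C_X(i)\cap C_X(i)^z$ is finite. Hence $i$ inverts $C_X\oo(y)$, and $C_X\oo(y)=Y$. This applies to all but finitely many $y\in Y$.

Let $W=N_X\oo(Y)$. If $W=Y$, then $Y$ and $M$ are both generous, although their conjugates meet trivially. So $W>Y$, and $i$ does not invert $W$. Thus $C_W(i)$ contains a non-trivial unipotent subgroup. The latter centralises infinitely many elements of $Y$, against the previous paragraph.
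\end{proof}

\begin{lemma}\label{l:odd}
Suppose that $X$ has no involutions, and has an automorphism $w$ with $w^2=1$ and $C_X\oo(w)$ unipotent. Then $X$ is soluble.
\end{lemma}
\begin{proof}
Take a counterexample of least rank and factor out its soluble radical. Let $I=w^X$, the set of involutions of $X\rtimes\gen{w}$. Every proper connected subgroup normalised by a member of $I$ is soluble. By \eqref{e:polar}, $C_X(w)$ is connected; it is non-trivial, and $X=[X,w]$ by minimality. Hence no non-trivial soluble subgroup is normalised by the generic member of $I$. Let $P\geq C_X(w)$ be a maximal $w$-invariant unipotent subgroup, and write $B=N_X\oo(P)=P\rtimes\tau$. As $P^x$ depends only on $w^x$, any two conjugates of $P$ are swapped by a member of $I$.

We claim that $P$ is TI. Otherwise let $J=P\cap P^x\neq1$ be maximal among intersections of distinct conjugates. Then $N_X\oo(J)$ is soluble; let $W=O_p(N_X\oo(J))$. The group $P_1=P\cap WJ$ contains $N_P\oo(J)$, so it is larger than $J$ and lies in no other conjugate of $P$. Therefore $N_W\oo(P_1)\leq O_p(B)=P$, and the normaliser condition in $WJ$ gives $W\leq P$. Likewise $W\leq P^x$. So $N_P\oo(J)\leq J$, which is absurd.

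Let $j\in I$ be generic. The set $I\cap jB$ has rank at least $\rk I-\rk(X/B)=\rk B-\rk C_X(w)$, and it lies in $j(B\cap B^j)$. Since $P\cap P^j=1$, the group $(B\cap B^j)\oo$ is a torus. Comparing ranks, it is a maximal torus of $B$, and $P=C_X(w)$. Now $[B,w]$ centralises $P$ and covers $B/P$, so $B=P\times\tau$. Hence $j$ normalises $\tau$, and $\tau=1$.

So $P$ is generous, and $X$ has no non-trivial torus. Take $x$ with $P^x\neq P$. Then $C_X(w)\cap C_X(w^x)=1$, so $w$ inverts the infinite group $C_X\oo(ww^x)$. By Lemma \ref{l:line} this group lies in some $P^h$. Both $w$ and $w^h$ normalise $P^h$, so they are conjugate under $N_X(P^h)$. Hence $w$ centralises $P^h$, a contradiction.
\end{proof}

\section{The Proof}

In \S\ref{s:weights} we develop weights and two criteria for linearity. In \S\ref{s:reductions} we use them to find, in a minimal counterexample, a subgroup $H$ which controls tori and involutions. The main division is then according to whether $H$ is strongly embedded (\S\ref{s:embedded}) or not (\S\ref{s:four}). The corollaries are derived in \S\ref{s:corollaries}.

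\subsection{Weights}\label{s:weights}

In this section $p$ is any prime, $V$ is a module of exponent $p$, and $\tau\neq1$ is a torus in a connected group $X$ acting faithfully on $V$. Endomorphisms act on the left.

\subsubsection*{More Material}

\begin{fact}{Wagner's Theorem}{\cite{Wagner}}
In an infinite field of finite Morley rank, possibly with additional structure, the model-theoretic algebraic closure of $\emptyset$ is an elementary substructure.
\end{fact}

\begin{notation*}
Let $k=\overline{\F}_p$ and $\Gamma=\Aut(k)\simeq\hat{\Z}$, with Frobenius element $\varphi$. Let $\Lambda=\Z[\Gamma]/(\varphi-p)$. Let $\hat\tau$ be the group of homomorphisms from the torsion of $\tau$ to $k^\times$, written additively. It is a profinite group and a $\Lambda$-module.
\end{notation*}

The ring $\Lambda$ is free over $\Z[1/p]$ on any transversal of $\Gamma/\gen{\varphi}$. The latter group is torsion-free, hence orderable. Taking the sign of the leading coefficient makes $\Lambda$ an ordered domain in which all elements of $\Gamma$ are positive. Let $\E$ be its ordered field of fractions.

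Let $A$ be a $\tau$-minimal module of exponent $p$ with non-trivial action. The Field Theorem identifies $A$ with some $\K_+$ and maps $\tau$ to $\K^\times$. Each identification of $k$ with the algebraic part of $\K$ gives a non-zero element of $\hat\tau$. These form one $\Gamma$-orbit, and we call them the \emph{weights} of $A$. A trivial module has weight $0$. The weights of a module, or of a $\tau$-invariant unipotent group, are those of its composition factors. They form finitely many $\Gamma$-orbits, hence a compact set. The restriction of a weight to a subtorus is a weight.

\subsubsection{Ordering the Weights}

\begin{proposition}\label{p:weights}
Let $\alpha,\mu\neq0$ and $\lambda$ be weights.
\begin{enumerate}
\item[(i)] If $a\in\Lambda$ and $a\alpha=0$, then $a=0$.
\item[(ii)] There are only finitely many $\gamma\in\Gamma$ with $\mu+\gamma\alpha\in\Gamma\lambda$.
\end{enumerate}
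\end{proposition}
\begin{proof}
(i) Let $\tau_1\leq\K^\times$ be the image of $\tau$ in the field attached to $\alpha$. By indecomposability there is $n$ such that each element of $\K$ is a sum of at most $n$ elements of $\tau_1$. The Frobenius map is an automorphism of $(\K;+,\cdot,\tau_1)$, so in this structure the algebraic closure of $\emptyset$ is $k$. By Wagner's Theorem, each element of $k$ is a sum of at most $n$ elements of $\tau_1\cap k$, which is the image of $\alpha$.

Suppose $a\neq0$. The subgroup of $\Gamma$ generated by $\varphi$ and the elements occurring in $a$ has the form $\gen{\varphi}\times\Delta$ with $\Delta\simeq\Z^r$. Multiplying by a power of $p$, we may assume $a\in\Z[\Delta]$. Let $\Pi\subseteq\Delta$ be a cube with $m^r$ elements, and let $\iota:k\to k^\Pi$ map $x$ to $(\delta(x))_{\delta\in\Pi}$.

Each translate of $a$ supported in $\Pi$ is a character of $(k^\times)^\Pi$ which is trivial on $\iota(\tau_1\cap k)$. These characters are independent, since $\Z[\Delta]$ is a domain. So the Zariski closure of $\iota(\tau_1\cap k)$ has dimension $O(m^{r-1})$, and dimension $0$ if $r=0$. As $\iota$ is additive, the closure of $\iota(k)$ has at most $n$ times this dimension. For large $m$ it is therefore a proper subgroup of $k^\Pi$, and is killed by a non-zero additive polynomial. This is a linear relation between distinct automorphisms $\varphi^s\delta$ of $k$, against Dedekind's Lemma.

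(ii) If $\lambda=0$, then $\gamma$ is unique by (i). Otherwise apply a linear form on $\hat\tau\otimes_\Lambda\E$ which kills none of $\mu,\alpha,\lambda$. We get an equation $z+\gamma x=\gamma'y$ with fixed non-zero $x,y,z\in\Lambda$. Consider supports in $\Gamma/\gen{\varphi}$. The support of $z$ meets that of $\gamma x$ or that of $\gamma'y$. This leaves finitely many classes for one of $\gamma,\gamma'$, and then for the other.

We are left with finitely many equations $z+p^sx=p^ty$ in integers $s,t$. Applying a rational linear form, we may assume that $x,y,z$ are non-zero rationals. The $p$-adic valuation determines $t$ if $s$ is large, and $t-s$ if $-s$ is large. In both cases the equation then determines $s$. So there are finitely many solutions.
\end{proof}

Choose a total ordering of the $\E$-vector space $\hat\tau\otimes_\Lambda\E$. By (i), every non-zero weight is now \emph{positive} or \emph{negative}, and the sign is constant on $\Gamma$-orbits. Two weights which are not proportional over $\E$ are both positive for a suitable ordering.

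\subsubsection{Tame Endomorphisms and Root Groups}

For finite $F\leq\tau$, the space $V\otimes_{\F_p}k$ is the sum of the eigenspaces $V^F_\mu$ of $F$, where $\mu$ ranges over the weights of $V$. So any $f\in\End(V)$ splits into \emph{blocks} $V_\mu^F\to V_\lambda^F$. Let $\supp f$ be the set of pairs of weights $(\mu,\lambda)$ whose block is non-zero for every $F$. By compactness, each non-zero block comes from a pair in $\supp f$. For the same reason, if $(\mu,\lambda)\in\supp(ff')$ then there is $\nu$ with $(\mu,\nu)\in\supp f'$ and $(\nu,\lambda)\in\supp f$. The elements $\lambda-\mu$, for $(\mu,\lambda)\in\supp f$, are the \emph{shifts} of $f$.

Call $f$ \emph{tame} if for each $\mu\neq0$ there are only finitely many $\lambda$ with $(\mu,\lambda)\in\supp f$. This is our substitute for linearity on $[V,\tau]$. Let $e$ and $e_0$ be the projections of $V=[V,\tau]\oplus C_V(\tau)$. Then $f$ is tame if and only if $efe$ is. Endomorphisms commuting with $\tau$ have no non-zero shift, and are tame. If $f$ and $f'$ are tame, so are $f+f'$ and $fef'$. \emph{We do not claim this for $ff'$}, as there is no field on $C_V(\tau)$.

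Blocks are controlled by the generic element $g\in X$. For definable $\varepsilon\in\End(V)$:
\begin{equation}\label{e:generic}
\text{if a block of $\varepsilon g\varepsilon$ vanishes, then so does that block of $\varepsilon x\varepsilon$ for all $x\in X$.}
\end{equation}
To see this, extend scalars to a finite field only, so that $W=\varepsilon V_\mu^F$ is definable and connected. Among the groups $\sum_{y\in Y}yW$, with $Y\subseteq X$ definable and generic, there is a least one. It is $X$-invariant, so it contains every $xW$.

A \emph{root group} with \emph{root} $\alpha\neq0$ is a $\tau$-invariant unipotent subgroup $U\leq X$ such that $U/U'U^p$ has set of weights $\Gamma\alpha$. Let $X^+$ and $X^-$ be generated by the root groups with positive and negative roots respectively. Both are normalised by $C_X(\tau)$.

\begin{proposition}\label{p:roots}\
\begin{enumerate}
\item[(i)] Let $U\leq X$ be $\tau$-invariant and unipotent. Then every $u\in U$ is tame. If $U$ is a root group with root $\alpha$, the shifts of $u-1$ are non-empty sums of boundedly many elements of $\Gamma\alpha$.
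\item[(ii)] $X^+$ is unipotent, and for $x\in X^+$ the shifts of $x-1$ are positive. Symmetrically for $X^-$.
\item[(iii)] If $X$ is a $K$-group, then $X=\gen{X^-,C_X(\tau),X^+}$ and both sets $O_p(X)X^{\mp}C_X(\tau)X^{\pm}$ are generic.
\item[(iv)] Whenever these two sets are generic, all elements of $X$ are tame.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $\mathfrak{j}\leq\End(V)$ be spanned by the elements $u-1$, so that $\mathfrak{j}^d=0$ for some $d$. Let $U_n=U\cap(1+\mathfrak{j}^n)$. As in the theory of dimension subgroups, $u\mapsto u-1$ embeds $\bigoplus U_n/U_{n+1}$ in $\bigoplus\mathfrak{j}^n/\mathfrak{j}^{n+1}$ as a Lie subring, which generates it as an associative ring.

Fix $\mu\neq0$ and a finite $F\leq\tau$. Over $k$, take a homogeneous basis of this Lie ring made of $F$-eigenvectors, and lift it to eigenvectors in the respective $\mathfrak{j}^n\otimes k$. Their eigenvalues are restrictions of weights of $U$. Order them so that those which kill $V_\mu^F$ come last. The ordered monomials span $\mathfrak{j}\otimes k$. If such a monomial does not kill $V_\mu^F$, then it has fewer than $d$ factors, and none of them kills $V_\mu^F$.

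So if $(\mu,\lambda)\in\supp(u-1)$, there are $n<d$ weights $\alpha_s$ of $U$ and weights $\lambda_s$ of $V$ such that
\[\lambda=\mu+\alpha_1+\dots+\alpha_n\qquad\text{and}\qquad\mu+\alpha_s=\lambda_s\quad\text{for all }s\]
hold on $F$. By compactness we can choose them so that the equations hold in $\hat\tau$. By Proposition \ref{p:weights} there are finitely many possible $\alpha_s$, hence finitely many $\lambda$.

If $U$ is a root group, then $\mathfrak{j}/\mathfrak{j}^2$ is a quotient of $U/U'U^p$. So $\mathfrak{j}\otimes k$ is generated by eigenvectors with eigenvalues in $\Gamma\alpha$, and compactness gives the second claim.

(ii) By indecomposability, $X^+$ is a product of finitely many positive root groups. By (i), the shifts of the elements $x-1$ lie in a compact set of positive elements. Take $F$ on which no member of this set vanishes. Let $\mathfrak{r}$ be the ring generated by $X^+\tau$, and $\mathfrak{a}$ its ideal spanned by the $(x-1)t$ with $x\in X^+$ and $t\in\tau$. For this $F$, all diagonal blocks of elements of $\mathfrak{a}$ are zero.

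Suppose that $X^+$ acts non-trivially on an irreducible factor $A$ of $V$ under $X^+\tau$. Let $v\in A^n$ enumerate a non-zero, finite, $F$-invariant subgroup. As $\mathfrak{r}v$ is a direct sum of copies of $A=\mathfrak{a}A$, we have $v\in\mathfrak{a}v$. An element of $\mathfrak{a}$ which fixes $v$ has a non-zero diagonal block, a contradiction. So $X^+$ is unipotent.

(iii) Every $\tau$-minimal section $A$ of a $\tau$-invariant unipotent group is covered by a root group or by the centraliser of $\tau$. If $A$ has weight $0$, this is the Frattini argument. If $A$ has weight $\alpha\neq0$, let $U$ be a minimal connected, $\tau$-invariant subgroup covering it. For large $F$, idempotents of $\F_p[F]$ split $U/U'U^p$ along its orbits of weights, and minimality leaves only $\Gamma\alpha$. In particular $O_p(X)\leq\gen{X^-,C_X(\tau),X^+}$.

On each component of $X/O_p(X)$, the group $\tau$ acts through an algebraic maximal torus. This gives a homomorphism from the root lattice to $\hat\tau$ which sends roots to weights. The roots with positive, zero and negative image define two opposite parabolic subgroups. Their unipotent radicals are covered by $X^+$ and $X^-$, and their common Levi factor by $C_X(\tau)$. Since the big cell is open and dense, the claim follows.

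(iv) Let $g$ be generic and $\mu$ a positive weight. Write $g=ucx$ with $u\in O_p(X)X^-$, $c\in C_X(\tau)$ and $x\in X^+$. There are finitely many $\nu$ with $(\mu,\nu)\in\supp(cx)$, and \emph{all are positive}, hence non-zero. As $u$ is tame, there are finitely many $\lambda$ with $(\mu,\lambda)\in\supp g$. For negative $\mu$ use the other decomposition. So $g$ is tame, and we conclude by \eqref{e:generic}.
\end{proof}

\subsubsection{Two Criteria for Linearity}

\begin{proposition}\label{p:criterion}
Let $z$ be a definable automorphism of $V$ of finite order which normalises $X$ and centralises $\tau$. Let $\varepsilon\in\F_p[z]$ be an idempotent with $[\varepsilon V,\tau]\neq0$. Suppose that $V$ is irreducible under $X\gen{z}$ and that $\varepsilon g\varepsilon$ is tame for a generic $g\in X$. Then the action is linear.
\end{proposition}
\begin{proof}
Otherwise $\mathbb{D}=\End_{X\gen{z}}(V)$ is a finite field by Lemma \ref{l:Schur}. Let $\mu\neq0$ be a weight of $\varepsilon V$, and let $\gamma\in\Gamma$ fix pointwise the subfield of $k$ of order $|\mathbb{D}|$.

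Given $F$, the group $\varepsilon V$ has a simple $\mathbb{D}[F]$-submodule which we may identify with a finite subfield of $k$, on which $F$ acts through $\mu$. On it $\gamma^{-1}$ is $\mathbb{D}$-linear, so by Jacobson's density theorem it is induced by an element $f$ of the ring generated by $X\gen{z}$. The block $V_\mu^F\to V^F_{\gamma\mu}$ of $\varepsilon f\varepsilon$ is then non-zero. Since $z$ commutes with $F$ and $\varepsilon$, the same holds of $\varepsilon x\varepsilon$ for some $x\in X$.

By \eqref{e:generic}, $(\mu,\gamma\mu)\in\supp(\varepsilon g\varepsilon)$. There are infinitely many $\gamma$, and the $\gamma\mu$ are distinct by Proposition \ref{p:weights}. This contradicts tameness.
\end{proof}

Taking $z=\varepsilon=1$ and using Proposition \ref{p:roots}, we see that connected $K$-groups act linearly on their irreducible modules of exponent $p$. This recovers the linearity theorem of \cite{Borovik}. The second criterion does the gluing.

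\begin{proposition}\label{p:glue}
Suppose that $V$ is irreducible under $X=\gen{X^-,C_X(\tau),X^+}$. If $C_V(\tau)=0$, or if any two root groups generate with $\tau$ a $K$-group, then the action is linear.
\end{proposition}
\begin{proof}
Each element of $X$ is a product $cu_1\cdots u_n$, where $c\in C_X(\tau)$ and each $u_s$ lies in a root group. By Proposition \ref{p:criterion} it suffices to show that $eu_1\cdots u_ne$ is tame. Insert $1=e+e_0$ between the factors. Since $0$ is not a shift of $u_s-1$, we have $e_0u_se_0=e_0$. So we obtain a sum of products of terms $eu_se$ and
\[eu_se_0u_te=e(u_su_t)e-eu_seu_te.\]
The displayed terms vanish if $e_0=0$. Otherwise $u_su_t$ is tame by Proposition \ref{p:roots}, and so are they.
\end{proof}

\subsection{Reductions}\label{s:reductions}

We now take a counterexample $(G,V)$ to the first sentence of the Theorem with $\rk G$ minimal. The second sentence follows from the first and the structure of linear groups, since $O_p(G)=1$.

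\subsubsection{Proper Subgroups}

\begin{notation*}
Let $D(X)$ be the subgroup generated by the definable hulls of the $2$-tori of $X$. Let $X^{\infty}$ be the last term of the derived series of a connected group $X$.
\end{notation*}

\begin{proposition}\label{p:proper}
$V$ has odd prime exponent $p$, the centre of $G$ is finite, and $G=D(G)$ is non-soluble. Moreover, let $X<G$ be connected.
\begin{enumerate}
\item[(i)] $D(X)$ is a $K$-group, and $X=D(X)C_X(\theta)$ where $\theta$ is the hull of a maximal $2$-torus of $X$.
\item[(ii)] If $P\leq X$ is connected and perfect, with no simple algebraic quotient, then $P$ has no involutions and centralises $D(X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \cite[Theorem 4]{LW}, $V$ is not torsion-free, so it has prime exponent $p$. Suppose $p=2$. Then $G$ has no non-trivial $2$-torus and $O_2(G)=1$. By \cite[Proposition X.2]{ABC}, such a group is a central product of quasi-simple algebraic groups and of a group without involutions. So $G$ has a non-trivial, connected, normal $K$-subgroup, and Lemma \ref{l:Schur} linearises the action. Hence $p$ is odd and $D(G)\neq1$. By Lemma \ref{l:Schur} and minimality, $G=D(G)$ and $Z(G)$ is finite. In particular $G$ is not soluble.

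(i) On each irreducible factor of $V$ under $X$, either $D(X)$ acts trivially or, by minimality, $X$ acts linearly. So $D(X)$ is a $K$-group. The factorisation is the Frattini argument.

(ii) Where $X$ acts linearly, $P$ acts trivially. So on each factor one of $P$ and $D(X)$ acts trivially. It follows that $P$ has no non-trivial $2$-torus, hence no involution, and that $[P,D(X)]\leq Q=O_p(X)$.

Let $\theta$ be the hull of any $2$-torus of $X$. Then $PQ=QC_{PQ}(\theta)$. The group $P_1=C\oo_{PQ}(\theta)^\infty$ covers $PQ/Q$ and has no simple algebraic quotient. Let $Q_1=[Q,\theta]$, so that $Q=Q_1C_Q(\theta)$ and $Q_1=[Q_1,\theta]$. On every composition factor of $Q_1/Q_1'$ under $P_1\theta$, the central torus $\theta$ acts non-trivially. These factors are linear by Lemma \ref{l:Schur}, so $P_1$ centralises them. Being perfect, $P_1$ centralises $Q_1$. Thus $P_1$ is normal in $Q_1C_{PQ}(\theta)=PQ$, with nilpotent quotient. Therefore $P\leq P_1\leq C_X(\theta)$.
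\end{proof}

\subsubsection{A Dichotomy}

\begin{notation*}
Let $T$ be a maximal torus of $G$, and $\Theta$ the hull of its maximal $2$-torus. Let $\Sigma$ be generated by the proper connected subgroups of $G$ containing $\Theta$.
\end{notation*}

\begin{proposition}\label{p:dichotomy}
One of the following occurs.
\begin{description}
\item[Uniqueness case.] $\Sigma<G$. It contains every connected soluble subgroup which contains a non-trivial torus of $\Sigma$, and every proper connected subgroup which contains a non-trivial $2$-torus of $\Sigma$.
\item[Rank one case.] $Z(G)=1$, the Pr\"ufer $2$-rank of $G$ is $1$, and proper connected subgroups with involutions are $K$-groups. For any subtorus $1\neq\tau\leq T$, the group $C_G(\tau)=C_G(T)$ is soluble and $C_V(\tau)=C_V(T)$. The groups $G^\pm$ attached to $T$ have rank at least $\rk T$.
\end{description}
\end{proposition}
\begin{proof}\
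\begin{step}
If $\Sigma<G$, we are in the uniqueness case.
\end{step}
\begin{proofstep}
Let $\tau\neq1$ be a torus of $\Sigma$. Conjugating in $\Sigma$, we may assume $\tau\leq T$. Then $C_G(\tau)\leq\Sigma$. The groups $G^\pm$ attached to $\tau$ are unipotent and normalised by $\Theta$, so they lie in $\Sigma$ too. By Proposition \ref{p:roots}(iii), so does every connected $K$-group containing $\tau$. The last claim now follows from Proposition \ref{p:proper}(i).
\end{proofstep}

Suppose from now on that $\Sigma=G$.

\begin{step}
$C_G(\Theta)$ is soluble, and proper connected subgroups containing $\Theta$ are $K$-groups.
\end{step}
\begin{proofstep}
Here take $G^\pm$ with respect to $\Theta$. By Propositions \ref{p:proper}(i) and \ref{p:roots}(iii), $G=\gen{G^-,C_G(\Theta),G^+}$. The $2$-tori of $P=C_G(\Theta)^\infty$ are central, so $P$ has no simple algebraic quotient. Apply Proposition \ref{p:proper}(ii) in the two proper subgroups $G^\pm C_G(\Theta)$. It shows that $P$ centralises $G^\pm=[G^\pm,\Theta]$, so $P$ is normal in $G$. It then centralises all conjugates of $\Theta$, which generate $G$. So $P=1$, and Proposition \ref{p:proper}(i) gives the rest.
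\end{proofstep}

\begin{step}
We are in the rank one case.
\end{step}
\begin{proofstep}
We have just seen that $G$ is generated by connected soluble subgroups containing $T$. So it is generated by $C_G(T)$ and the root groups of $T$. By Proposition \ref{p:glue}, $C_V(T)\neq0$ and $G=\gen{T,U_1,U_2}$ for two root groups, with roots $\alpha$ and $\beta$ say. A central element of prime order either has order $p$ or lies in $T$. In both cases it fixes a non-zero vector, against irreducibility. So $Z(G)=1$.

As $G$ is not soluble, no ordering gives $\alpha$ and $\beta$ the same sign. Hence they are proportional over $\E$, with opposite signs. All shifts of elements of $G$ lie in $\Lambda\alpha+\Lambda\beta$. Every root has a non-zero $\Lambda$-multiple which is such a shift, by Proposition \ref{p:roots}(i). Every weight of $V$ is such a shift, by \eqref{e:generic} and since $C_V(T)$ generates $V$. So any root, and any non-zero weight of $V$, is an element $\nu$ with $a\nu=b\alpha$ for some non-zero $a,b\in\Lambda$.

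Let $\tau\neq1$ be a subtorus of $T$. By Proposition \ref{p:weights}(i) applied to $\tau$, if one such $\nu$ vanishes on $\tau$ then they all do. But then $\tau$ centralises $U_1$ and $U_2$, and is central. So none does. This gives $C_V(\tau)=C_V(T)$. The $K$-group $C_G(\tau)$ contains no root group of $T$, so it equals $C_G(T)$. Finally, each of $G^\pm$ has a section $\K_+$ on which $T$ acts through $\K^\times$ with finite kernel. Hence $\rk G^\pm\geq\rk T$ and the Pr\"ufer $2$-rank is $1$. In particular every connected subgroup with an involution contains a conjugate of $\Theta$.
\end{proofstep}
This proves the dichotomy.
\end{proof}

In the uniqueness case the module has no further part to play, and we replace $G$ by $G/Z(G)$. The group-theoretic conclusions of Propositions \ref{p:proper} and \ref{p:dichotomy} are preserved. So in both cases $Z(G)=O_p(G)=1$.

\begin{notation*}
In the uniqueness case let $H=N_G(\Sigma)$. In the rank one case let $H$ be the centraliser of the involution of $T$.
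\end{notation*}

\begin{proposition}\label{p:H}
$H=N_G(H\oo)$ is proper. Each non-trivial torus, and each involution, lies in exactly one conjugate of $H\oo$. In the uniqueness case so does each element of prime order other than $p$. If $H_1\neq H_2$ are conjugates of $H$, then $(H_1\cap H_2)\oo$ is unipotent.
\end{proposition}
\begin{proof}
Existence follows from the torality principles. In the uniqueness case $\Sigma$ is not normal, as $G=D(G)$, so $H\oo=\Sigma$. Let $s\in\Sigma\cap\Sigma^g$ have prime order other than $p$. The proper subgroup $C_G\oo(s)$ contains maximal tori of both groups. So it lies in both, and $\Sigma=\Sigma^g$.

In the rank one case, $H\oo$ has a unique involution $i$ by torality, whence $H=N_G(H\oo)$. If $\tau\neq1$ is a torus of $H\cap H^g$, then $i$ and $i^g$ lie in $C_G(\tau)$. This is a conjugate of $C_G(T)\leq H\oo$, so $i=i^g$.

Thus $J=(H_1\cap H_2)\oo$ has no non-trivial torus. In the rank one case it is a $K$-group, hence unipotent. In the uniqueness case $J^\infty$ centralises $D(H_1\oo)$ and $D(H_2\oo)$ by Proposition \ref{p:proper}(ii). These generate $G$, so $J$ is soluble, hence unipotent.
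\end{proof}

For an involution $a$, let $H_a$ be the conjugate of $H$ with $a\in H_a\oo$. Then $C_G(a)\leq H_a$. Likewise $C_G(\tau)\leq H$ for every non-trivial torus $\tau\leq H$.

\subsection{The Strongly Embedded Analysis}\label{s:embedded}

In this section we suppose that $H$ is strongly embedded: each involution lies in only one conjugate of $H$. If $i\in H_1$ and $j\in H_2\neq H_1$ are involutions, then $d(ij)$ contains no involution, since one would lie in $H_1\cap H_2$. So any two conjugates of $H$ are swapped by an involution.

\subsubsection{Removing the Uniqueness Case}

\begin{proposition}\label{p:SEU}
In the uniqueness case, $H$ is not strongly embedded.
\end{proposition}
\begin{proof}
Choose conjugates $H_1\neq H_2$ of $H$ so that $J=H_1\oo\cap H_2\oo$ has maximal rank, and then maximal degree. By Proposition \ref{p:H}, $J$ is a nilpotent $p$-group, possibly trivial.

\begin{step}
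$N\oo_{H_s}(J)\not\leq J$ for $s=1,2$.
\end{step}
\begin{proofstep}
Let $D=D(H_s\oo)$. The connected group $H_s\oo$ acts on $D/O_p(D)$ by inner automorphisms. A $p$-subgroup of a connected algebraic group in characteristic $p$ lies in a Borel subgroup. So $J$ normalises a connected soluble subgroup $U\rtimes\tau$ of $D$, with $U$ unipotent, $\tau\neq1$ a torus, and $[J,\tau]\leq U$. If $U\leq J$, then $\tau$ normalises $J$. Otherwise use the normaliser condition in $UJ$.
\end{proofstep}

Let $N=N_G\oo(J)J$ and $\overline N=N/J$. Let $M_s\neq1$ be the image of $N\oo_{H_s}(J)$ in $\overline N$. By the choice of $J$, each $M_s$ is TI and equal to its connected normaliser, and $M_1\cap M_2=1$. Both are generous, so $M_2$ meets a conjugate of $M_1$ non-trivially. Hence $H_2=H_1^n$ for some $n\in N$.

\begin{step}
Some involution $i\in H_1$ normalises $J$.
\end{step}
\begin{proofstep}
We may assume $J\neq1$, so that $N_G\oo(J)$ is proper. If it had an involution, it would lie in a conjugate of $H$ meeting both $H_1$ and $H_2$ in rank greater than $\rk J$. So $N$ has no involutions. Let $j$ be an involution swapping $H_1$ and $H_2$. Then $jn^{-1}$ lies in $H_1\cap N_G(J)$ and has order $2$ modulo $N$. Now lift torsion.
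\end{proofstep}

\begin{step}
Contradiction.
\end{step}
\begin{proofstep}
Let $j=i^n\in H_2$. We have $C\oo_{\overline N}(i)\leq M_1$ and $C\oo_{\overline N}(j)\leq M_2$. So $i$ and $j$ invert the infinite group $Y=C\oo_{\overline N}(\overline{ij})$. By Lemma \ref{l:line}, $Y$ lies in a conjugate of $M_1$, or in a connected soluble group with a non-trivial torus. Either way, using Proposition \ref{p:dichotomy}, the connected preimage of $Y$ lies in a conjugate $H_3$ of $H$. This preimage has rank greater than $\rk J$, so $H_3$ is unique. Hence $i,j\in H_3$, and $H_1=H_3=H_2$.
\end{proofstep}
The proposition is proved.
\end{proof}

\subsubsection{Removing the Rank One Case}

Here the module comes back. As in the last section of the Pr\"ufer rank $2$ analysis of \cite{Bingo}, we work on the subgroup inverted by an involution. It is invariant under the centraliser and has no zero weight.

\begin{proposition}\label{p:SER}
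In the rank one case, $H$ is not strongly embedded.
\end{proposition}
\begin{proof}
Suppose it is, so that distinct involutions never commute. Fix an involution $i$. If $i$ normalises a connected group with involutions, then it normalises a maximal $2$-torus of that group, and so belongs to it.

\begin{step}\label{st:p}
Every product of two involutions is a $p$-element.
\end{step}
\begin{proofstep}
Let $j\neq i$ be an involution, and let $s\in d(ij)$ have prime order $q\neq p$. Both $i$ and $j$ invert $s$, so $q\neq2$. By torality $C_G\oo(s)$ contains a maximal torus. So $i\in C_G\oo(s)$, a contradiction.
\end{proofstep}

The group $[G,i]$ is not unipotent. Let $N\leq G$ be minimal among connected, $i$-invariant subgroups with $[N,i]$ not unipotent. Let $R=O_p(N)$ and $\overline N=N/R$. Let $C=C_N(i)$; by \eqref{e:polar} it is connected, and it is a $K$-group. If $X<N$ is connected and $i$-invariant, then $i$ centralises $X/O_p(X)$. So $X=O_p(X)C_X(i)$ is a $K$-group.

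\begin{step}\label{st:N}
$N=[N,i]$, every quotient of $N$ which is a $K$-group is unipotent, and $C$ contains a non-trivial torus.
\end{step}
\begin{proofstep}
By Step \ref{st:p}, $[N,i]$ is generated by $p$-elements inverted by $i$. So $[N,i,i]=[N,i]$, whence $N=[N,i]$, and soluble quotients of $N$ are unipotent. Suppose that $N$ has a simple algebraic quotient. It is some $\PSL_2(\K)$, and $i\in N$ has non-trivial image in it. This image inverts a non-trivial torus, against Step \ref{st:p}.

In particular $N$ is not soluble. If $C$ has no non-trivial torus, then $C$ is unipotent and $i\notin N$. So $N$ has no involutions, against Lemma \ref{l:odd}.
\end{proofstep}

\begin{step}\label{st:self}
No $i$-invariant unipotent subgroup $W\leq N$ satisfies $N_N\oo(W)=W$.
\end{step}
\begin{proofstep}
Suppose $W$ does; then $R<W$. We claim that $N_N\oo(J)\leq W$ for every connected, $i$-invariant $J$ with $R<J\leq W$. Let $J$ be a maximal counterexample, and consider the $K$-group $X=N_N\oo(J)$. The group $J_1=N_W\oo(J)$ is larger than $J$, so $N_X\oo(J_1)\leq(X\cap W)\oo=J_1$. By \eqref{e:K}, $X=J_1\leq W$. This proves the claim.

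If $J=RC_W\oo(i)$ is larger than $R$, then it is its own connected normaliser in the $K$-group $RC$. By \eqref{e:K} the latter is unipotent, against Step \ref{st:N}. So $i$ inverts $\overline W$. All but finitely many $y\in\overline W$ are non-central in $\overline N$. For those, the preimage of $C\oo_{\overline N}(y)$ is a $K$-group containing $W$, so equals $W$ by \eqref{e:K}. Hence $\overline W$ is generous in $\overline N$. This is impossible, since $\overline N$ has a non-trivial torus.
\end{proofstep}

Fix a maximal torus $T_C$ of $C$ and an irreducible factor $A$ of $V$ under $N\gen{i}$. Then let $g\in N$ be generic.

\begin{step}\label{st:dec}
$g=cwc'$, where $c,c'\in C$ and $w$ lies in a unipotent subgroup of $N$ normalised by a torus $1\neq\tau\leq T_C$.
\end{step}
\begin{proofstep}
Let $j=i^g$. Since $\overline N=[\overline N,i]$ is not abelian, the image of $ij=[i,g]$ is not central. Its connected centraliser is infinite, and normalised by $i$ and $j$. So there is a connected group $X$ with $R<X<N$ normalised by $i$ and $j$. Take $X$ maximal. By Step \ref{st:self} it is not unipotent.

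Let $W=O_p(X)$. Both $i$ and $j$ centralise $X/W$. So $i$ centralises a non-trivial torus $\tau\leq X$, and $j$ centralises a maximal torus $\tau^w$ of $W\tau$, where $w\in W$. Now $j$ and $i^w$ are involutions of $C_G(\tau^w)$, so they are equal and $g\in Cw$. It remains to conjugate $\tau$ into $T_C$ by an element of $C$.
\end{proofstep}

\begin{step}
Contradiction.
\end{step}
\begin{proofstep}
Take weights with respect to the torus $\tau$ of Step \ref{st:dec}. As it is a subtorus of $T_C$, the element $g$ is still generic over it. Let $\varepsilon=(1-i)/2$. Every maximal torus containing $\tau$ contains $i$, so $C_V(\tau)\leq C_V(i)$ by Proposition \ref{p:dichotomy}. Hence $\varepsilon=e\varepsilon=\varepsilon e$. By Proposition \ref{p:roots}, the elements $c$, $w$ and $c'$ are tame. Since $\varepsilon$ commutes with $C$,
\[\varepsilon g\varepsilon=(\varepsilon c)\,e\,(\varepsilon w\varepsilon)\,e\,(c'\varepsilon)\]
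is tame on $V$, and therefore on $A$.

As $N=[N,i]$ acts non-trivially on $A$, we have $[\varepsilon A,\tau]=\varepsilon A\neq0$. By Proposition \ref{p:criterion}, $N$ acts linearly on $A$. Its image is a $K$-group, hence unipotent by Step \ref{st:N}. This contradicts the irreducibility of $A$.
\end{proofstep}
This ends the strongly embedded analysis.
\end{proof}

\subsection{The Four-Group Analysis}\label{s:four}

\subsubsection*{More Material}

\begin{fact}{Geometric Theorem}{Deloro and Wiscons \cite{DW}}
Let $X$ be a connected group of finite Morley rank with involutions but no infinite elementary abelian $2$-subgroup. Let $C<X$ be a connected TI subgroup of finite index in its normaliser. Then some product of two involutions lies in no conjugate of $C$.
\end{fact}

\begin{notation*}
By Propositions \ref{p:SEU} and \ref{p:SER} there is an involution $b\in H$ with $H_b\neq H$. It normalises a maximal $2$-torus of $H\oo$, so it commutes with an involution $a\in H\oo$. Let $A=\gen{a,b}$. Thus $H=H_a$ and $A\leq H_a\cap H_b$.
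\end{notation*}

\subsubsection{Commutativity}

\begin{proposition}\label{p:abelian}
$b$ inverts $H\oo$. It also inverts every unipotent subgroup normalised by $H\oo A$. In the rank one case, $\rk G\leq3\rk H$.
\end{proposition}
\begin{proof}\
\begin{step}
$H\oo$ is soluble.
\end{step}
\begin{proofstep}
By Proposition \ref{p:H}, $C_H\oo(b)\leq H\cap H_b$ is unipotent. An involution acting on a non-trivial product of quasi-simple algebraic groups in odd characteristic centralises a non-trivial torus. So the $K$-group $D(H\oo)$ is soluble, and $(H\oo)^\infty$ has no simple algebraic quotient. By Proposition \ref{p:proper}(ii) it has no involutions, and by Lemma \ref{l:odd} it is trivial.
\end{proofstep}

\begin{step}\label{st:local}
Let $X<G$ be connected and $A$-invariant. Then $X$ is soluble, or we are in the rank one case and $X/O_p(X)\simeq\pSL_2(\K)$. Every $A$-invariant unipotent subgroup of $X$ lies in $O_p(X)$.
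\end{step}
\begin{proofstep}
First suppose that $X$ has no involutions. If both $C_X(a)$ and $C_X(b)$ contain non-trivial tori, then $H_a$ and $H_b$ contain maximal tori of $X$. So $H_a^x=H_b$ for some $x\in X$. The involutions $a$ and $a^x$ are conjugate under $d(aa^x)\leq X\cap H_b$, so $a\in H_b\oo$, a contradiction. Hence one of the soluble groups $C_X\oo(a)$ and $C_X\oo(b)$ is unipotent, and $X$ is soluble by Lemma \ref{l:odd}.

Now suppose that $X$ has an involution. In the uniqueness case it lies in a conjugate of $H\oo$. In the rank one case it is a $K$-group of Pr\"ufer $2$-rank $1$, in which non-trivial tori have soluble centralisers. So it is soluble, or $X/O_p(X)\simeq\pSL_2(\K)$.

The last claim is clear for soluble $X$. Otherwise $A$ acts faithfully on $X/O_p(X)$, because connected centralisers of involutions are soluble. A four-subgroup of $\PGL_2(\K)$ fixes no point of the projective line, so it normalises no non-trivial unipotent subgroup.
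\end{proofstep}

\begin{step}\label{st:gen}
$G=\gen{H_a\oo,H_b\oo}$, and in the rank one case $\rk G\leq3\rk H$.
\end{step}
\begin{proofstep}
This is clear in the uniqueness case. In the rank one case, we first show that the involutions of $H_a$ other than $a$ form a single $H_a\oo$-class. Let $S$ be the maximal $2$-torus of $T$; it is the Sylow $2$-subgroup of $C_G(S)=C_G(T)$. Up to conjugacy such an involution $z$ normalises $S$, and so inverts it. Then $S\gen{z}$ is a Sylow $2$-subgroup of $N_G(S)=C_G(S)\gen{z}$, and all elements of $zS$ are $S$-conjugate. This proves the assertion, which holds equally for $H_b$.

The group $H_a=C_G(a)$ is disconnected, as it contains $b$. Let $g\in G$ be generic and $j=a^g$. By \eqref{e:polar}, $d(aj)$ contains an involution $z$, which commutes with $a$ and $j$. But $a$ and $j$ do not commute, since otherwise $a^G$ would generate a finite normal subgroup. So $z\neq a,j$. Take $h\in H_a\oo$ with $z^h=b$. Then $j^h$ and $a$ are involutions of $H_b$ other than $b$, so they are $H_b\oo$-conjugate. Thus $g\in H_aH_b\oo H_a\oo$, and $H_a\oo H_b\oo H_a\oo$ is generic.
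\end{proofstep}

\begin{step}
Conclusion.
\end{step}
\begin{proofstep}
Distinct maximal $A$-invariant unipotent subgroups have finite intersection. Otherwise take two with $J=(W_1\cap W_2)\oo\neq1$ of maximal rank. By Step \ref{st:local}, $O_p(N_G\oo(J))$ contains $N\oo_{W_1}(J)$ and $N\oo_{W_2}(J)$, which are larger than $J$. A maximal $A$-invariant unipotent subgroup containing it then equals both $W_1$ and $W_2$.

For $s=a,b$, let $W_s$ be any maximal unipotent subgroup normalised by $H_s\oo A$. It contains $O_p(H_s\oo)$. If $W_s\neq1$, then $W_s=O_p(N_G\oo(W_s))$. By Step \ref{st:local} and the normaliser condition, it is then maximal as an $A$-invariant unipotent subgroup. So if $W_a\cap W_b$ were infinite, $W_a=W_b$ would be normal in $G$ by Step \ref{st:gen}. Hence $W_a\cap W_b$ is finite. It contains the unipotent groups $C\oo_{H_a}(b)$ and $C\oo_{W_a}(b)$, which are therefore trivial. So $b$ inverts $H_a\oo$ and $W_a$.
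\end{proofstep}
The proposition is proved.
\end{proof}

\subsubsection{The Last Two Contradictions}

\begin{proposition}
The rank one case does not occur.
\end{proposition}
\begin{proof}
Write $H\oo=T\times U$, and take $G^\pm$ with respect to $T$. By Proposition \ref{p:roots}(ii), comparing the signs of shifts gives $C_{G^\pm}(T)=1$ and $G^\mp\cap TG^\pm=1$.

Suppose $U\neq1$, and let $X=N_G\oo(U)$. By Proposition \ref{p:abelian}, $b$ inverts both $T$ and $O_p(X)$. So these commute, and $O_p(X)=U$. Now $U$ normalises $G^+$, so $X$ contains the infinite group $C\oo_{G^+}(U)$. Hence $X\neq UT$, and $X$ is not soluble. By Step \ref{st:local} of Proposition \ref{p:abelian}, $X/U\simeq\pSL_2(\K)$. So $X$ is generated by $U$ and conjugates of $T$, and centralises $U$. On the other hand $b$ centralises a non-trivial torus of $X$, so it is the involution of a maximal torus of $X$. Thus $b$ both centralises and inverts $U$, which is absurd.

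So $H\oo=T$. Both sets $G^\mp TG^\pm$ have rank at least $3\rk T\geq\rk G$, so they are generic. By Propositions \ref{p:roots}(iv) and \ref{p:criterion} the action on $V$ is linear, a contradiction.
\end{proof}

\begin{proposition}
The uniqueness case does not occur.
\end{proposition}
\begin{proof}
Let $C=H\oo$. It is abelian and is a maximal proper connected subgroup. As $Z(G)=1$, it is the connected centraliser of each of its non-trivial elements. So $C$ is TI, and $C_G(C)\leq C_G(T)=C$.

Let $i,j$ be involutions. If $H_i=H_j$, then $ij$ lies in a conjugate of $C$. Otherwise $C_G(i)\cap C_G(j)$ is finite, so $i$ and $j$ invert $Y=C_G\oo(ij)\neq1$. By Lemma \ref{l:line} and Proposition \ref{p:dichotomy}, $Y$ lies in a conjugate $C_1$ of $C$. Then $i$ and $j$ normalise $C_1$ and do not belong to it. So they have finite centralisers in $C_1$, and invert it. Hence $ij\in C_G(C_1)=C_1$.

Every product of two involutions thus lies in a conjugate of $C$, against the Geometric Theorem.
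\end{proof}

There is no counterexample, and the Theorem is proved.\qed

\subsection{The Corollaries}\label{s:corollaries}

In characteristic $0$ we use a theorem of Borovik and Burdges, of which a proof is published in \cite{DW}: a simple, definable subgroup of $\GL_n(\K)$ with an involution is Zariski-closed.

\begin{proof}[Proof of Corollary \ref{c:CZ}]
The group is connected and not soluble, so $V\oo$ has an irreducible factor. The action on this factor is faithful, hence linear. Conclude by the Theorem in characteristic $p$, and by the result just quoted in characteristic $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:transitive}]
Some element swaps a generic pair of vectors, so $G$ has an involution by torsion lifting. By the Theorem, $G\leq\GL_n(\K)$ with $V\simeq\K^n$. The Zariski closure of $G$ is connected, perfect and transitive on $V\setminus\{0\}$. By Knop's classification \cite{Knop} it is $\SL_n$, or $\mathrm{Sp}_n$, or $G_2<\mathrm{Sp}_6$ in characteristic $2$. A generic orbit on $V^2$ excludes an invariant symplectic form, so the closure is $\SL_n(\K)$.

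The simple group $G/Z(G)\leq\PGL_n(\K)$ has involutions, as Sylow $2$-subgroups of $G$ are infinite. In characteristic $0$ it is therefore closed. In characteristic $p$ it is a simple algebraic group over some algebraically closed field. By \cite{BT}, its dense embedding in $\PGL_n(\K)$ is a field embedding followed by an isogeny. The image of the field is a definable infinite subfield of $\K$, hence is all of $\K$. In both cases $G=\SL_n(\K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pseudo}]
Let $L=[V,R]$ and $W=C_V(R)$. The group $R$ is regular on $L\setminus\{0\}$, so it contains an involution, and the action of $G$ is $\K$-linear for some $\K$. As $R$ has an eigenvector in $L$, this space is a line, and $R\simeq\K^\times$ is closed. Hence $N=\gen{R^G}$ is a connected algebraic group. As in Lemma \ref{l:Schur}, $V$ is a direct sum of isomorphic irreducible $N$-modules. Since $\dim L=1$, there is only one.

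The big cell $U^-C_N(R)U^+$ attached to $R$ is dense in $N$. Here $U^--1$ is a subspace of $\mathrm{Hom}_\K(L,W)$, and $U^+-1$ is a subspace of $\mathrm{Hom}_\K(W,L)$. By irreducibility $U^-L$ spans $V$, so the first subspace is all of $\mathrm{Hom}_\K(L,W)$. Dually, the second is all of $\mathrm{Hom}_\K(W,L)$. These transvections generate $\SL(V)$, and together with $R$ they generate $\GL(V)$.
\end{proof}

\begin{thebibliography}{BBC07}\small

\bibitem[AB08]{AB} T.~Alt\i nel and J.~Burdges. On analogies between algebraic groups and groups of finite Morley rank. \emph{J. London Math. Soc.} 78, 2008.

\bibitem[ABC08]{ABC} T.~Alt\i nel, A.~Borovik and G.~Cherlin. \emph{Simple Groups of Finite Morley Rank}. American Mathematical Society, 2008.

\bibitem[AC99]{AC} T.~Alt\i nel and G.~Cherlin. On central extensions of algebraic groups. \emph{J. Symbolic Logic} 64, 1999.

\bibitem[BB12]{BBPseudo} A.~Berkman and A.~Borovik. Groups of finite Morley rank with a pseudoreflection action. \emph{J. Algebra} 368, 2012.

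\bibitem[BB24]{BBAffine} A.~Berkman and A.~Borovik. Primitive permutation groups of finite Morley rank and affine type. arXiv:2405.07307.

\bibitem[BB26]{BBKebap} A.~Berkman and A.~Borovik. The \c{S}i\c{s} Kebap Theorem: a generic identification theorem for groups of finite Morley rank. arXiv:2608.01161.

\bibitem[BBC07]{BBC} A.~Borovik, J.~Burdges and G.~Cherlin. Involutions in groups of finite Morley rank of degenerate type. \emph{Selecta Math.} 13, 2007.

\bibitem[BC09]{BC} J.~Burdges and G.~Cherlin. Semisimple torsion in groups of finite Morley rank. \emph{J. Math. Logic} 9, 2009.

\bibitem[BD16]{Bingo} A.~Borovik and A.~Deloro. Rank 3 bingo. \emph{J. Symbolic Logic} 81, 2016.

\bibitem[BD19]{Survey} A.~Borovik and A.~Deloro. Binding groups, permutation groups and modules of finite Morley rank. arXiv:1909.02813.

\bibitem[BN94]{BN} A.~Borovik and A.~Nesin. \emph{Groups of Finite Morley Rank}. Oxford University Press, 1994.

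\bibitem[Bor24]{Borovik} A.~Borovik. Finite group actions on abelian groups of finite Morley rank. \emph{Model Theory} 3, 2024.

\bibitem[BT73]{BT} A.~Borel and J.~Tits. Homomorphismes ``abstraits'' de groupes alg\'ebriques simples. \emph{Ann. of Math.} 97, 1973.

\bibitem[Che05]{Cherlin} G.~Cherlin. Good tori in groups of finite Morley rank. \emph{J. Group Theory} 8, 2005.

\bibitem[CJ04]{CJ} G.~Cherlin and \'E.~Jaligot. Tame minimal simple groups of finite Morley rank. \emph{J. Algebra} 276, 2004.

\bibitem[Del09]{DActions} A.~Deloro. Actions of groups of finite Morley rank on small abelian groups. \emph{Bull. Symbolic Logic} 15, 2009.

\bibitem[DJ16]{DJ} A.~Deloro and \'E.~Jaligot. Involutive automorphisms of $N_\circ^\circ$-groups of finite Morley rank. \emph{Pacific J. Math.} 285, 2016.

\bibitem[DW20]{DW} A.~Deloro and J.~Wiscons. The geometry of involutions in ranked groups with a TI-subgroup. \emph{Bull. London Math. Soc.} 52, 2020.

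\bibitem[Fr\'e18]{Frecon} O.~Fr\'econ. Simple groups of Morley rank 3 are algebraic. \emph{J. Amer. Math. Soc.} 31, 2018.

\bibitem[Kno83]{Knop} F.~Knop. Mehrfach transitive Operationen algebraischer Gruppen. \emph{Arch. Math.} 41, 1983.

\bibitem[LW93]{LW} J.~Loveys and F.~Wagner. Le Canada semi-dry. \emph{Proc. Amer. Math. Soc.} 118, 1993.

\bibitem[Mus04]{Mustafin} Y.~Mustafin. Structure des groupes lin\'eaires d\'efinissables dans un corps de rang de Morley fini. \emph{J. Algebra} 281, 2004.

\bibitem[Poi01]{Poizat} B.~Poizat. Quelques modestes remarques \`a propos d'une cons\'equence inattendue d'un r\'esultat surprenant de Monsieur Frank Olaf Wagner. \emph{J. Symbolic Logic} 66, 2001.

\bibitem[Wag01]{Wagner} F.~Wagner. Fields of finite Morley rank. \emph{J. Symbolic Logic} 66, 2001.

\end{thebibliography}

\end{document}
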